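\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bs}{\mathbf{s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Magnitude and the shape of convex planar domains]{The magnitude function determines a generic analytic convex planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much of the shape of a planar domain is recorded by Leinster's magnitude. For a convex domain $X$ with analytic boundary of positive curvature, we prove a Poisson formula for $\M_X(R)=\mathrm{Mag}(R\cdot X)$. Beyond all orders in $1/R$, this function contains an exponential term for each billiard path which meets $\partial X$ orthogonally at both ends, provided these paths are nondegenerate. We deduce that, within an open and dense class of such domains, $\M_X$ determines $X$ up to isometry. No symmetry is assumed.
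\end{abstract}

\maketitle

\section*{Introduction}

Leinster's magnitude \cite{leinster} is an invariant of metric spaces which originates in enriched category theory and behaves like an effective number of points. For a finite subset $\Xi$ of a Euclidean space, the matrix $(\e^{-|x-y|})_{x,y\in\Xi}$ is positive definite, and $\mathrm{Mag}(\Xi)$ is the sum of the entries of its inverse. The magnitude of a compact set $X$ is the supremum of the magnitudes of its finite subsets, see \cite{meckes}. Its magnitude function is $\M_X(R):=\mathrm{Mag}(R\cdot X)$, $R>0$.

A central problem is to decide which geometric properties of $X$ can be read off from $\M_X$. Leinster and Willerton \cite{leinwill} conjectured that, for convex $X$, it is a polynomial whose coefficients are multiples of the intrinsic volumes. Barcel\'o and Carbery \cite{barcarbs} showed that this is false. For smooth domains of odd dimension, Gimperlein and Goffeng \cite{gimpgoff} obtained instead an asymptotic expansion at $R=\infty$, and in \cite{willmore} they found the Willmore energy in its fourth term. So magnitude carries more information than the conjecture predicted. Together with Louca \cite{ggl,gglsemi} they extended the expansion to even dimensions. In the plane, with $\kappa$ the curvature of the boundary, it reads
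\begin{equation}\label{local}
2\pi\M_X(R)\sim |X|R^2+\frac32|\partial X|R+\frac98\int_{\partial X}\kappa\,\rd s+\sum_{j\geq3}c_j(X)R^{2-j}.
\end{equation}
The $c_j$ are integrals of polynomials in $\kappa$ and its derivatives, like the coefficients of the heat trace. This led to the following analogue of Kac's problem \cite[Section 3.3]{ggl}.

\begin{question}
Does the function $\M_X$ determine the domain $X$ up to isometry?
\end{question}

Balls are determined among smooth domains, by the isoperimetric inequality. On the other hand, Meckes observed that in odd dimensions a cavity can be moved inside a ball without changing the magnitude function. Both facts can be found in \cite[Section 3.3]{ggl}. O'Hara \cite{ohara} proved a uniqueness theorem for generic finite metric spaces. For planar domains we know of no uniqueness result beyond the disk.

In this paper we answer the question for generic analytic convex domains in the plane. Let $\mathcal D$ be the space of compact convex domains in $\R^2$ with smooth boundary of positive curvature, equipped with the $C^\infty$-topology. The domains with real analytic boundary are dense in $\mathcal D$.

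\begin{thm}\label{inverse}
There is an open, dense and isometry invariant set $\mathcal G\subseteq\mathcal D$ with the following property. If $X,\tilde X\in\mathcal G$ have real analytic boundaries and $\M_X=\M_{\tilde X}$, then $X$ and $\tilde X$ are isometric.
\end{thm}

The set $\mathcal G$ is described in Definition \ref{defG}. Both domains are required to be generic and analytic, as in the corresponding theorems for the Laplace spectrum by Zelditch \cite{zelditch} and Hezari--Zelditch \cite{hezzel}. Those theorems also assume a symmetry of the domain, which Theorem \ref{inverse} does not.

The proof uses global information which lies beyond all orders of \eqref{local}. Let $\gamma:\T\to\partial X$, $\T=\R/|\partial X|\mathbb Z$, be a parametrization by arc length, and set
$$\Delta_k:=\{(s_0,\dots,s_k)\in\T^{k+1}:s_{i-1}\neq s_i\text{ for all }i\},\qquad L_k:=\sum_{i=1}^k|\gamma(s_i)-\gamma(s_{i-1})|.$$
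An \emph{orthogonal path} with $k\geq1$ chords is a critical point $\bs\in\Delta_k$ of $L_k$. It is a billiard path in $X$ which is perpendicular to $\partial X$ at both ends. We call it \emph{nondegenerate} if the Hessian of $L_k$ at $\bs$ is invertible. An \emph{analytic symbol} is a formal series $b=\sum_{j\ge0} b_jR^{-j}$ with $|b_j|\leq C^{j+1}j!$. We write $b(R)$ for its sum over $j\leq\delta_0|R|$, where $\delta_0>0$ is a sufficiently small constant.

\begin{thm}\label{poisson}
Let $X\in\mathcal D$ have real analytic boundary. For each $\varphi_1<\pi/2$, $\M_X$ extends holomorphically to all large $R$ with $|\arg R|<\varphi_1$. Let $T>0$, and assume that the orthogonal paths of length at most $T$ are nondegenerate. Then they are finite in number, and there are analytic symbols $b_\emptyset$, $b_\bs$ and an angle $\varphi_0<\pi/2$ such that
\begin{equation}\label{poissonformula}
\M_X(R)=R^2b_\emptyset(R)+\sum_{L_k(\bs)\leq T}R^{\frac{1-5k}{2}}\e^{-RL_k(\bs)}b_\bs(R)+O\big(|R|^C\e^{-T\Re R}\big)
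\end{equation}
as $R\to\infty$ along any ray with $\varphi_0<\arg R<\pi/2$. The sum runs over orthogonal paths $\bs$, and $k$ is the number of chords of $\bs$. The leading coefficient of every $b_\bs$ is non-zero.
\end{thm}

For example, consider a chord of length $\ell$ which is normal to $\partial X$ at both ends. Let $\kappa_0,\kappa_1$ be the curvatures there and $m$ the Morse index. The two orientations of the chord contribute to \eqref{poissonformula} the leading term
$$\frac{3\,i^m}{8\pi}\,\frac{\e^{-R\ell}}{(R\ell)^2\,|(1-\ell\kappa_0)(1-\ell\kappa_1)-1|^{1/2}}.$$
Rays near the imaginary axis are used because an analytic symbol defines a function only up to $O(\e^{-c|R|})$. On such rays this ambiguity is smaller than $\e^{-T\Re R}$.

Magnitude is computed by an exterior problem for the nonlocal operator $(1-\Delta)^{3/2}$, whose kernel couples boundary points across the interior of $X$. We solve this problem by an expansion into multiple reflections, in the spirit of Balian--Bloch \cite{balbloch} and of the Poisson formula for the wave trace \cite{guimel}. The tools are complex scaling along the normals of a convex obstacle, an idea taken from \cite{sjozwo}, and the calculus of analytic symbols \cite{bmkree,sjostrand}. To prove Theorem \ref{inverse} we follow Zelditch's strategy \cite{zelditch} of isolating the highest derivatives of the boundary in the stationary phase expansions at the iterates of one chord. Unlike a periodic orbit, an orthogonal path has endpoints, and this allows us to separate the two ends of the chord. Five iterates of the diameter suffice.

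Since $\mathcal G$ is open, Theorem \ref{inverse} implies a rigidity statement with a genericity assumption on only one of the domains.

\begin{cor}
Let $X\in\mathcal G$ have real analytic boundary. Any domain with real analytic boundary which is sufficiently close to $X$ in $\mathcal D$ and has the same magnitude function is isometric to $X$.
\end{cor}

\section*{Background and notation}

Unless stated otherwise, $X\in\mathcal D$ has real analytic boundary. Let $\nu$ be the outer unit normal, so that $\nu'=\kappa\gamma'$. For $s\neq s'$ put
$$\ell(s,s'):=|\gamma(s)-\gamma(s')|,\qquad \omega(s,s'):=\frac{\nu(s)\cdot(\gamma(s)-\gamma(s'))}{\ell(s,s')}\in(0,1].$$
Then $(\partial_s\ell)^2+\omega^2=1$. We set $\Delta_0:=\T$, $L_0:=0$, and
$$C_k:=\{\bs\in\Delta_k:\partial_{s_0}L_k=\dots=\partial_{s_{k-1}}L_k=0\}.$$
This is the set of billiard paths which start in the normal direction. It is parametrized by $s_0\in\T$ and hence compact. Moreover,
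\begin{equation}\label{halpern}
\min_{C_k}L_k\to\infty\quad\text{as }k\to\infty,\text{ locally uniformly in }X\in\mathcal D.
\end{equation}
Indeed, as in \cite{halpern}, the successive angles $\alpha_i\in(0,\pi/2]$ between the path and the boundary satisfy $\alpha_{i+1}=\alpha_i+O(\alpha_i^2)$. Thus $\alpha_{i+1}^{-1}\leq\alpha_i^{-1}+C$, and the $i$-th chord has length at least $c/i$.

\subsection*{The exterior problem}
Let $P=1-\Delta$ on $\R^2$. By a theorem of Meckes \cite{meckes},
\begin{equation}\label{variational}
2\pi\M_X(R)=\min\{\langle P^{3/2}u,u\rangle:u\in H^{3/2}(\R^2),\ u=1\text{ on }R\cdot X\}.
\end{equation}
As functions of the distance $r>0$, the kernels of $P^{-1/2}$ and $P^{3/2}=PP^{-1/2}P$ are
$$K(r)=\frac{\e^{-r}}{2\pi r}\qquad\text{and}\qquad G(r)=\frac{3}{2\pi}\e^{-r}\big(r^{-3}+3r^{-4}+3r^{-5}\big).$$
We parametrize the exterior of $R\cdot X$ by $Y=R\gamma(s)+\tau\nu(s)$, $(s,\tau)\in\T\times\R_+$, and let $R$ become complex. Throughout,
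$$R=\lambda\e^{i\varphi},\qquad|\varphi|<\pi/2,\qquad h=1/R.$$
The area element is $\rd Y=(R+\kappa\tau)\rd s\rd\tau$, and $P$ becomes
$$P_R=1-(1+h\kappa\tau)^{-1}\big(\partial_\tau(1+h\kappa\tau)\partial_\tau+h^2\partial_s(1+h\kappa\tau)^{-1}\partial_s\big).$$
The distance $r$ between $Y$ and $Y'$ is the principal square root of
\begin{equation}\label{rsquare}
r^2=R^2\ell^2+2R\ell\big(\omega(s,s')\tau+\omega(s',s)\tau'\big)+\tau\tau'|\nu(s)-\nu(s')|^2+(\tau-\tau')^2 .
\end{equation}
By convexity, this polynomial in $R$ has non-negative coefficients. We define
$$K_Rf:=\int_{\T\times\R_+}K(r)f(s',\tau')\,\rd Y',\qquad A_R:=P_RK_RP_R.$$
Sobolev norms on $\T\times\R_+$ are defined by identifying it with the real domain $\R^2\setminus\lambda X$ through $y=\lambda\gamma(s)+\tau\nu(s)$. We write $\dot H^n$ for the elements of $H^n(\R^2)$ supported in the closure of this domain, and $\bar H^n$ for the space of restrictions to it.

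Fix a smooth function $w_0(\tau)$ which is $0$ for $\tau\leq1$ and $1$ for $\tau\geq2$. Analytic continuation of the identity $P^{-1/2}1=1$ gives, for $\tau>2$,
\begin{equation}\label{source}
1-A_Rw_0=P_R\Big(K_RP_R(1-w_0)+R^2\int_XK(r_x)\,\rd x\Big),
\end{equation}
where $r_x^2=R^2|\gamma(s)-x|^2+2R\tau\,\nu(s)\cdot(\gamma(s)-x)+\tau^2$.

\begin{prop}\label{exterior}
Let $|\varphi|\leq\varphi_1<\pi/2$. Let $\lambda$ be large and $\epsilon\geq0$ small, depending on $\varphi_1$.
\begin{enumerate}[a)]
\item For each $n\in\R$, the operator $\e^{\epsilon\tau}A_R\e^{-\epsilon\tau}:\dot H^n\to\bar H^{n-3}$ is bounded uniformly in $R$. For $n=3/2$ it has a uniformly bounded inverse.
\item With $v:=A_R^{-1}(1-A_Rw_0)$, a holomorphic extension of $\M_X$ is given by
\begin{equation}\label{magformula}
2\pi\M_X(R)=R^2|X|+\int_{\T\times\R_+}(1-w_0-v)\,\rd Y .
\end{equation}
\end{enumerate}
\end{prop}

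\begin{proof}
a) The terms in \eqref{rsquare} have arguments $0$, $\varphi$ or $2\varphi$, and their moduli add up to $|y-y'|^2$. Hence $\Re r\geq c|y-y'|$. The map $y\mapsto Y$ has bounded first derivatives, and its higher derivatives are $O(1/\lambda)$, also in an interior collar of width $c\lambda$. The lower bound therefore persists for $\tau,\tau'\geq-1$. There the kernel $\mathsf k(y,y')$ of $K_R$ satisfies
$$|(\partial_y+\partial_{y'})^\alpha\partial_{y'}^\beta\mathsf k|\leq C_{\alpha\beta}|y-y'|^{-1-|\beta|}\e^{-c|y-y'|}.$$
Thus $K_R$ is the restriction of a pseudodifferential operator on $\R^2$ whose symbol stays in a bounded subset of $S^{-1}_{1,0}$, and conjugation by $\e^{\epsilon\tau}$ changes the symbol by $O(\epsilon)$. This proves boundedness and reduces invertibility to the case $\epsilon=0$.

We now freeze coefficients. On a ball of fixed radius $\Lambda$, the operator $A_R$ differs by $O_\Lambda(1/\lambda)$ from the Fourier multiplier $(1+\xi^2/\beta^2+\zeta^2)^{3/2}$. Here $\xi$ and $\zeta$ are the tangential and normal frequencies, and $\beta$ is the value of $(R+\kappa\tau)/(\lambda+\kappa\tau)$ at the center. Since $|\arg\beta|\leq\varphi_1$ and $c\le|\beta|\le1$, this multiplier is uniformly invertible from $H^{3/2}$ to $H^{-3/2}$. If the ball meets the boundary, we use the coordinates $(\lambda s,\tau)$ and $\beta=\e^{i\varphi}$. The multiplier then factors as $(\varpi-i\zeta)^{3/2}(\varpi+i\zeta)^{3/2}$, where $\varpi=(1+\xi^2/\beta^2)^{1/2}$ satisfies $\Re\varpi\geq c(1+|\xi|)$. The half-plane problem has the bounded Wiener--Hopf inverse
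\begin{equation}\label{wienerhopf}
(\varpi+\partial_\tau)^{-3/2}\,1_{\tau>0}\,(\varpi-\partial_\tau)^{-3/2}.
\end{equation}
Take a partition of unity $\sum\phi_i^2=1$ at scale $\Lambda$, and let $B_i$ be the corresponding model inverses. Commutators with the $\phi_i$ are $O(1/\Lambda)$, and the kernel of $A_R$ decays exponentially. So $\sum\phi_iB_i\phi_i$ is a two-sided inverse of $A_R$ up to errors of norm $O(1/\Lambda)+O_\Lambda(1/\lambda)$. Choosing first $\Lambda$ and then $\lambda$ large proves a).

b) The function $1-A_Rw_0$ is smooth, and it is $O(\lambda^C\e^{-c\tau})$ by \eqref{source}. By a) with $\epsilon>0$, the right hand side of \eqref{magformula} converges and is holomorphic in $R$. For real $R$, extend $u=1-w_0-v$ by $1$ to $R\cdot X$. Then $u\in H^{3/2}(\R^2)$, and $P^{3/2}u$ is supported in $R\cdot X$. Hence $u$ is the minimizer in \eqref{variational}, and $\langle P^{3/2}u,u\rangle=\langle P^{3/2}u,1\rangle=\int u$.
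\end{proof}

\subsection*{Analytic symbols}
The constants in Proposition \ref{exterior} may deteriorate as $\varphi\to\pi/2$. What we need to control is the exponential rate of the errors.

\begin{deef}
A quantity is \emph{negligible} if there are $c>0$ and $\varphi_0<\pi/2$ such that it is $O(\e^{-c\lambda})$ on every ray with $\varphi_0<\varphi<\pi/2$. The implied constant may depend on $\varphi$, but $c$ may not. A distribution $f$ on $\T\times\R_+$ is negligible in a given norm if $\|\e^{\epsilon\tau}f\|$ is negligible, where $\epsilon>0$ is sufficiently small depending on $\varphi$.
\end{deef}

An analytic symbol on a complex open set, with values in a Banach space, is a series $a=\sum a_jh^j$ with holomorphic coefficients such that $\sup\|a_j\|\leq C^{j+1}j!$. When used as a function, it is summed over
$$j\leq N:=\lfloor\delta_0\lambda\rfloor.$$
Only finitely many symbols will occur, and $\delta_0$ is chosen after all other constants which are independent of $\varphi$. The truncated sum is then bounded for $|h|\leq c/N$, and its last terms are negligible.

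All cut-off functions are of Ehrenpreis type \cite[Theorem 1.4.2]{hormander}. They depend on $N$, equal $1$ on a fixed set, are supported in a fixed compact neighborhood of it, and satisfy $|\partial^\alpha\chi|\leq C(CN)^{|\alpha|}$ for $|\alpha|\leq2N$. We extend them to complex arguments $x+iy$ by their Taylor polynomials of degree $N$ at $x$. Then
\begin{equation}\label{dbar}
|\chi|\leq C\e^{CN|y|},\qquad|\bar\partial\chi|\leq CN(C|y|)^N.
\end{equation}
We shall use the method of analytic stationary phase in the following form.

\begin{lem}\label{phase}
Let $\Phi\geq0$ be real analytic and $b$ an analytic symbol near the support of a cut-off $\chi$ in $\R^n$. Set $I:=\int\chi\e^{-R\Phi}b\,\rd x$.
\begin{enumerate}[a)]
\item If $\rd\Phi\neq0$ on the support of $\chi$, then $I$ is negligible. This holds locally uniformly in parameters, and also for differences, products and derivatives of cut-offs.
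\item Suppose that $\Phi$ has a single critical point $x_0$ in the support, which is nondegenerate of index $m$, and that $\chi=1$ near $x_0$. Then $I=R^{-n/2}\e^{-R\Phi(x_0)}b'(R)$ up to a negligible error. Here $b'$ is the formal stationary phase series. It is an analytic symbol, and $b_0'=i^m(2\pi)^{n/2}|\det\Phi''(x_0)|^{-1/2}b_0(x_0)$.
\end{enumerate}
\end{lem}

For both statements one moves the contour to $x-i\delta\nabla\Phi(x)$ with $\delta$ small. This increases $\Re(R\Phi)$ by at least $c\delta\lambda|\nabla\Phi|^2$, and the error in Stokes' formula is negligible by \eqref{dbar}. Part a) follows at once. For $\varphi$ close to $\pi/2$ the new contour is a good contour through $x_0$, uniformly in $\varphi$, and b) follows from \cite[Section 2]{sjostrand}.

\section*{Proof of Theorem \ref{poisson}}

We construct an approximation to the function $v$ in Proposition \ref{exterior}. For $\eta>0$ and $n\in\{-1,0,1,2\}$, let $E^n_\eta$ be the space of all $f$ with $\e^{\eta\tau}f\in W^{n,3/2}(\R_+)$, where for $n=2$ we require $f(0)=f'(0)=0$. An \emph{$E^n$-symbol} on $\Delta_k$ is a formal series which, near each compact subset of $\Delta_k$, is an analytic symbol with values in some $E^n_\eta$. We write the points of $\Delta_k$ as $(\sigma,s)$ with $s=s_k$, and define
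$$I_k[a](s,\tau):=\int_{\T^k}\chi_k(\sigma,s)\,\e^{-RL_k(\sigma,s)}a(\sigma,s,\tau)\,\rd\sigma,\qquad I_0[a]:=a.$$
Here $\chi_k$ is a cut-off in $\Delta_k$ which equals $1$ near $C_k$. By Lemma \ref{phase}, its choice has a negligible effect. The action of $A_R$ on $I_k[a]$ has a local part and a part which adds one chord. We first describe both as formal operators.

\subsection*{The formal operators}
Put $\psi(s):=L_k(\sigma,s)$. Then $|\psi'|<1$, and $\omega:=(1-\psi'^2)^{1/2}$ equals $\omega(s_k,s_{k-1})$, or $1$ if $k=0$.

With $t=h\tau$ and $t'=h\tau'$, Equation \eqref{rsquare} reads
$$r^2=R^2(s'-s)^2\,Z(s,s',t,t')+(\tau-\tau')^2$$
near $s'=s$, where $Z$ is analytic and $Z(s,s,t,t')=(1+\kappa t)(1+\kappa t')$. Let $s'=S(s,z,t,t')$ be the local inverse of $z=(s'-s)\sqrt Z$, and set $J:=(1+\kappa(S)t')\partial_zS$. In the variable $\rho=Rz$ we have
$$r^2=\rho^2+(\tau-\tau')^2,\qquad\rd Y'=J\,\rd\rho\,\rd\tau',\qquad J(s,0,t,t)=1.$$
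We define
\begin{equation}\label{formalK}
K^\psi b(s,\tau):=\int_0^\infty\!\!\int_\R K\big(\sqrt{\rho^2+(\tau-\tau')^2}\big)\,\e^{-(\psi(S)-\psi(s))/h}\,J\,b(S,\tau')\,\rd\rho\,\rd\tau'.
\end{equation}
Here $S$ and $J$ are evaluated at $(s,h\rho,h\tau,h\tau')$, and the integrand is expanded in powers of $h$ and integrated term by term. The exponent has the form $-\rho\Psi(s,h\rho,h\tau,h\tau')$, where $\Psi$ is analytic and $\Psi(s,0,0,0)=\psi'(s)$. So on a compact subset of $\Delta_k$ we have $|\Psi|\leq p<1$ whenever the last three arguments are small. Let $P^\psi$ be the expansion of $\e^{R\psi}P_R\e^{-R\psi}$ in powers of $h$, and put $A^\psi:=P^\psi K^\psi P^\psi$.

\begin{lem}\label{solve}
The operator $A^\psi$ maps $E^2$-symbols bijectively onto $E^{-1}$-symbols, and its leading term is $(\omega^2-\partial_\tau^2)^{3/2}$. For $k=0$, the series $1-A^0w_0$ is an $E^{-1}$-symbol.
\end{lem}

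\begin{proof}
Fix a compact subset of $\Delta_k$ and a small $\eta_0>0$. For $\eta\leq\eta_0$, consider the bounded holomorphic $E^n_\eta$-valued functions on the complex $\eta$-neighborhood of this set. Call a series $Q=\sum Q_jh^j$ of operators between two such scales of spaces \emph{admissible} if
\begin{equation}\label{admissible}
\|Q_j\|_{\eta\to\eta'}\leq f_j\Big(\frac{j}{\eta-\eta'}\Big)^j\quad\text{for }\frac{\eta_0}2\le\eta'<\eta\le\eta_0,\qquad\text{with }f_j\leq C^{j+1}.
\end{equation}
Admissible series preserve analytic symbols. As in \cite[Section 1]{sjostrand}, one estimates $Q_iQ_j'$ by dividing $[\eta',\eta]$ in the ratio $i:j$. This shows that $\sum f_jx^j$, formed with the best constants $f_j$, is submultiplicative in $Q$. Hence admissible series can be composed. If $Q_0$ has a bounded inverse, the Neumann series for small $x$ gives an admissible inverse of $Q$.

By Cauchy's estimates and the inequality $\tau^j\e^{-(\eta-\eta')\tau}\leq(j/(\eta-\eta'))^j$, the series $P^\psi$ is admissible from $E^2$ to $E^0$ and from $E^1$ to $E^{-1}$. Its leading term is $\omega^2-\partial_\tau^2$.

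We claim that $K^\psi$ is admissible from $E^0$ to $E^1$. Its leading term is convolution with $\int K(\sqrt{\rho^2+\tau^2})\e^{-\psi'\rho}\rd\rho$, that is, $(\omega^2-\partial_\tau^2)^{-1/2}$. For $j\geq1$, the coefficient of $h^j$ in the integrand of \eqref{formalK} is $K(r)\sum_{m\leq j}q_{jm}\partial_s^mb(s,\tau')$. By Cauchy's estimates, $q_{jm}$ and its first derivatives in $(\rho,\tau,\tau')$ are bounded by
$$\frac{C^{j+1}}{m!}(1+|\rho|)^m(1+|\rho|+\tau+|\tau'|)^{j-m}\e^{p|\rho|}.$$
Moreover, $q_{jm}=0$ at $r=0$, because $S=s$ and $J=1$ there. For small $\eta_0$ it follows that
$$|Kq_{jm}|+|\partial_\tau(Kq_{jm})|\leq\frac{C^{j+1}j^j}{m!\,(\eta-\eta')^{j-m}}\,\e^{(\eta-\eta')\tau}\,\frac{\e^{-(1-p)r/2}}{r}.$$
Since $\|\partial_s^m\|_{\eta\to\eta'}\leq m!(\eta-\eta')^{-m}$, Young's inequality gives \eqref{admissible}.

Thus $A^\psi$ is admissible, with the stated leading term. That term is an isomorphism $E^2_\eta\to E^{-1}_\eta$ for $\eta<\Re\omega$, and its inverse is \eqref{wienerhopf} with $\varpi=\omega$. Indeed, the weight only shifts $\omega$ by $\pm\eta$ in the two factors. Each factor preserves supports in one half-line and gains $3/2$ derivatives. Multiplication by $1_{\tau>0}$ is bounded on the Bessel potential space of order $1/2$ over $L^{3/2}$, since $1/2<2/3$; see \cite{grubb}. This proves the first assertion.

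Finally, let $k=0$. If $\tau'$ ranges over all of $\R$ in \eqref{formalK}, the resulting series maps $1$ to $1$, since for real $h\to0$ it is the asymptotic expansion of $\int_{\R^2}K=1$. The estimates above also apply to $b=1_{\tau'<0}$, because $\e^{\eta\tau'}b\in L^{3/2}(\R)$. Therefore $1-K^01$ is an $E^1$-symbol. As $P^0w_0-1$ is an $E^0$-symbol and $P^01=1$, the last assertion follows.
\end{proof}

Now let $s$ and $s'$ stay a fixed distance apart. For $|h|(1+\tau+\tau')\leq c$, the function
$$r-R\ell=\omega(s,s')\tau+\omega(s',s)\tau'+O\big(|h|(\tau+\tau')^2\big)$$
is holomorphic in $h$, $s$ and $s'$. Hence so is
\begin{equation}\label{farkernel}
F(s,\tau,s',\tau';h):=R^2\e^{R\ell}G(r)(R+\kappa(s')\tau')=O(\e^{-c(\tau+\tau')}).
\end{equation}
By Cauchy's estimates, its $j$-th Taylor coefficient in $h$ is at most $C^{j+1}j!\,\e^{-c(\tau+\tau')/2}$. Let $a$ be an $E^2$-symbol on $\Delta_k$, or let $k=0$ and $a=w_0$. Then
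$$(Fa)(\sigma,s',s,\tau):=\int_0^\infty F(s,\tau,s',\tau';h)\,a(\sigma,s',\tau')\,\rd\tau',$$
expanded in powers of $h$, is an $E^0$-symbol on $\Delta_{k+1}$. Its leading term is
\begin{equation}\label{Fleading}
\frac{3}{2\pi\ell^3}\,\e^{-\omega(s,s')\tau}\int_0^\infty\e^{-\omega(s',s)\tau'}a_0(\sigma,s',\tau')\,\rd\tau'.
\end{equation}

\subsection*{One reflection}
The next proposition is the main analytic step.

\begin{prop}\label{reflection}
Let $a$ be an $E^2$-symbol on $\Delta_k$, or let $k=0$ and $a=w_0$. Up to an error which is negligible in $\bar H^{-3/2}$,
\begin{equation}\label{onestep}
A_RI_k[a]=I_k[A^\psi a]+h^2I_{k+1}[Fa].
\end{equation}
\end{prop}

\begin{proof}
If $a=w_0$, we subtract $1$ from both sides. We have $W^{n,3/2}(\R^2)\subseteq H^{n-1/3}(\R^2)$. So by Proposition \ref{exterior}, all terms are $O(\lambda^C)$ in the weighted $\bar H^{-4/3}$-norm. By interpolation, it suffices to show that the error is negligible in $W^{-2,3/2}\subseteq\bar H^{-7/3}$. We choose small constants $\delta_3\gg\delta_2\gg\delta_1\gg\delta_0$, in this order and independently of $\varphi$.

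\emph{Step 1: large $\tau$ or $\tau'$.} Suppose that $\max(\tau,\tau')\geq\delta_1\lambda$ and $\max(\tau,\tau')\geq2\min(\tau,\tau')$. We claim that
\begin{equation}\label{uniform}
\Re r\geq c(\tau+\tau')\qquad\text{uniformly for }0\leq\varphi\leq\pi/2.
\end{equation}
The quotient $r^2/(\tau+\tau')^2$ is a continuous function of $s$, $s'$, $R/(\tau+\tau')$ and $\tau/(\tau+\tau')$, and these variables range over a compact set. By \eqref{rsquare}, the quotient is positive if $s=s'$ or if $R/(\tau+\tau')$ is real. Otherwise it has positive imaginary part, because $\omega>0$. So it avoids $(-\infty,0]$, which proves \eqref{uniform}. In the same way, $\Re r_x\geq c\tau$ in \eqref{source} for $\tau\geq\delta_1\lambda$.

A truncated symbol with values in $E^n_\eta$ is negligible on $\tau>\delta_1\lambda/2$. Together with \eqref{uniform} and \eqref{source}, this shows that both sides of \eqref{onestep} are negligible on $\tau>\delta_1\lambda$. We may therefore assume $\tau\leq2\delta_1\lambda$. By \eqref{uniform}, the integrals below can then be restricted to $\tau'\leq4\delta_1\lambda$.

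\emph{Step 2: away from the diagonal.} Let $\theta=\theta(s'-s)$ be a cut-off which is $1$ on $[-\delta_3/2,\delta_3/2]$ and is supported in $(-\delta_3,\delta_3)$. Let $K_\theta$ be the operator with kernel $\theta K(r)$. The operator $P_R$ is symmetric with respect to $\rd Y$, and $a=\partial_\tau a=0$ at $\tau=0$. Integrating by parts, we see that $A_R-P_RK_\theta P_R$ acts on $I_k[a]$ by the kernel $(1-\theta)G(r)$, plus terms which contain a derivative of $\theta$.

For $\tau+\tau'\leq6\delta_1\lambda$, the Taylor series of \eqref{farkernel} converges geometrically. So, up to a negligible error, the kernel $(1-\theta)G(r)$ gives $h^2I_{k+1}[Fa]$, formed with the cut-off $\chi_k(\sigma,s')(1-\theta)$. For small $\delta_3$ this cut-off equals $1$ near $C_{k+1}$. The remaining terms are powers of $R$ times integrals of the same type, with cut-offs vanishing near $C_{k+1}$. They are negligible by Lemma \ref{phase}.

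\emph{Step 3: near the diagonal.} By Lemma \ref{phase}, derivatives falling on $\chi_k$ give negligible terms. Hence $P_RI_k[b]=I_k[P^\psi b]$ up to a negligible error, both for $b=a$ and for $b=K^\psi P^\psi a$. It remains to show that $K_\theta I_k[b]-I_k[K^\psi b]$ is negligible for $b:=P^\psi a$.

For $|s'-s|\leq\delta_3$, Lemma \ref{phase} allows us to replace $\chi_k(\sigma,s')$ by $\chi_k(\sigma,s)$ in $I_k[b](s',\tau')$. By Fubini's theorem it is then enough to prove that
\begin{equation}\label{nearclaim}
\int_0^{4\delta_1\lambda}\!\!\int\theta K(r)\e^{-R\psi(s')}b(s',\tau')(R+\kappa(s')\tau')\,\rd s'\rd\tau'-\e^{-R\psi(s)}K^\psi b(s,\tau)
\end{equation}
is negligible, uniformly for $(\sigma,s)\in\operatorname{supp}\chi_k$ and $\tau\leq2\delta_1\lambda$.

Fix $\tau'\neq\tau$ and consider the half $s'>s$ of the inner integral. The other half is treated symmetrically in the upper half-plane. For real $s'>s$, Equation \eqref{rsquare} shows that $0\leq\arg\rho\leq\varphi$. The function $K(r)$ is holomorphic where $\Re\rho>0$. We replace the segment $[s,s+\delta_3]$ by the contour which follows the curve $\rho>0$ until $\Im s'=-\delta_2$, and then runs horizontally to $s+\delta_3-i\delta_2$.

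To justify this, put $\Phi:=hr+\psi(s')$. Where $|s'-s|\geq\delta_2/2$, both $h\rho$ and $hr$ are within $O_{\delta_2}(\delta_1)$, in $C^1$, of the analytic continuation of $\ell(s,\cdot)$. The latter has derivative $1+O(\delta_3)$, while $\psi\geq0$ on the real axis and $|\psi'|\leq p<1$. Therefore $\Re\rho$ and $\Re(R\Phi)$ are at least $c\delta_2\lambda$ on the horizontal part. In the strip $\delta_3/2\leq\Re(s'-s)\leq\delta_3$, both are non-negative on the real axis and increase as $\Im s'$ decreases. By the maximum principle, $\Re\rho>0$ between the two contours, so Stokes' formula applies. By \eqref{dbar}, the horizontal part and the term containing $\bar\partial\theta$ are negligible.

We are left with $\e^{-R\psi(s)}$ times the integral \eqref{formalK}, not yet expanded in $h$. It is taken over $\tau'\leq4\delta_1\lambda$ and over a real $\rho$-interval with endpoints close to $\pm\delta_2\lambda$. In the factor which multiplies $K(r)$, including the truncated symbol $b$, replace $h$ by an independent variable $h'$. This factor is holomorphic and bounded by $\e^{p|\rho|}B(\tau')$ in the disk
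$$|h'|(N+|\rho|+\tau+\tau')\leq c_0 .$$
Here $c_0$ is independent of $\delta_0,\delta_1,\delta_2$, and $B$ is bounded in $L^{3/2}+L^\infty$ by the mean value property. The disk contains $\{|h'|\leq2|h|\}$. So at $h'=h$ the factor differs from its Taylor polynomial of degree $N$ by at most $2^{-N}\e^{p|\rho|}B(\tau')$. By Cauchy's estimates, this polynomial is bounded for all real $\rho$ and all $\tau'\ge0$ by
$$(N+1)\exp\big(p|\rho|+C\delta_0(N+|\rho|+\tau+\tau')\big)B(\tau').$$
Outside the range of integration we have $r\geq2\delta_1\lambda\geq\tau$. Since $K(r)$ decays like $\e^{-r}$ and $\delta_0\ll\delta_1$, the integration can be extended to $\R\times\R_+$ with a negligible error. The result is the truncated series $K^\psi b$, so \eqref{nearclaim} is negligible.
\end{proof}

\subsection*{Summing the reflections}
By Lemma \ref{solve}, there are unique $E^2$-symbols $a^{(k)}$ on $\Delta_k$ with
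$$A^0a^{(0)}=1-A^0w_0,\qquad A^\psi a^{(1)}=-F(w_0+a^{(0)}),\qquad A^\psi a^{(k)}=-Fa^{(k-1)}\quad(k\geq2).$$
By \eqref{halpern}, we can choose $k_0\geq1$ and $\chi_{k_0+1}$ so that $L_{k_0+1}>T$ on the support of $\chi_{k_0+1}$. Put $\tilde v:=\sum_{k=0}^{k_0}h^{2k}I_k[a^{(k)}]$. Proposition \ref{reflection} gives, up to a negligible error,
$$A_R(w_0+\tilde v)-1=h^{2k_0+2}I_{k_0+1}[Fa^{(k_0)}]=O(\lambda^C\e^{-T\Re R}).$$
For $\varphi$ close enough to $\pi/2$, negligible errors also satisfy the last bound. By Proposition \ref{exterior}, so does $\e^{\epsilon\tau}(v-\tilde v)$ in $\dot H^{3/2}$. Inserting $\tilde v$ into \eqref{magformula}, we obtain
\begin{equation}\label{balianbloch}
\M_X(R)=R^2b_\emptyset(R)-\sum_{k=1}^{k_0}\frac{R^{1-2k}}{2\pi}\int_{\Delta_k}\chi_k\,\e^{-RL_k}\beta^{(k)}\,\rd\bs+O(\lambda^C\e^{-T\Re R}),
\end{equation}
with the analytic symbols
\begin{align*}
2\pi b_\emptyset&:=|X|+h\int_\T\int_0^\infty(1-w_0-a^{(0)})(1+h\kappa\tau)\,\rd\tau\rd s,\\
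\beta^{(k)}&:=\int_0^\infty a^{(k)}\,(1+h\kappa(s_k)\tau)\,\rd\tau.
\end{align*}

\begin{lem}\label{amplitude}
The coefficient $\beta^{(k)}_j$ is a universal smooth function of the $(j+1)$-jets of $\gamma$ at $s_0,\dots,s_k$. With $\ell_i=\ell(s_{i-1},s_i)$, $\omega_i^\pm=\omega(s_i,s_{i\pm1})$ and $\omega_k^+:=0$, we have
$$\beta_0^{(k)}=\Big(-\frac3{2\pi}\Big)^k\frac{1}{\omega_0^+(1+\omega_0^+)^{3/2}}\prod_{i=1}^k\frac{1}{\ell_i^3\,(2\omega_i^-)^{3/2}(\omega_i^-+\omega_i^+)^{5/2}}.$$
\end{lem}

\begin{proof}
The Taylor coefficients of degree $i$ of $(S-s)/z$ and of $J$ in $(z,t,t')$ are polynomials in $\kappa$ and its derivatives. By scaling, they are homogeneous of weight $i$ when $\kappa^{(n)}$ has weight $n+1$. So they depend only on the $(i+1)$-jet of $\gamma$. The coefficients of degree $i$ of $\Psi$ involve in addition $\psi',\dots,\psi^{(i+1)}$. It follows that the coefficient of $h^j\partial_s^m$ in $K^\psi$ depends only on jets of order $j-m+1$. By inspection, the same holds for $P^\psi$ and $F$. The first claim now follows by induction on $k$ and $j$.

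By \eqref{wienerhopf}, the leading term of $w_0+a^{(0)}$ is $\Gamma(3/2)^{-1}\int_0^\tau t^{1/2}\e^{-t}\rd t$. Its Laplace transform at $\omega$ is $\omega^{-1}(1+\omega)^{-3/2}$. Likewise, the solution of $(\omega^2-\partial_\tau^2)^{3/2}a=\e^{-\omega\tau}$ is $(2\omega)^{-3/2}\tau^{3/2}\e^{-\omega\tau}/\Gamma(5/2)$. Its Laplace transform at $\omega'$ is $(2\omega)^{-3/2}(\omega+\omega')^{-5/2}$. The formula follows from \eqref{Fleading}.
\end{proof}

The critical points of $L_k$ with $L_k\leq T$ lie in the compact set $C_k$ and are nondegenerate, so they are finite in number. We split the integrals in \eqref{balianbloch} by cut-offs into neighborhoods of these points, a part on which $\rd L_k\neq0$, and a part on which $L_k>T$. Lemma \ref{phase} then gives \eqref{poissonformula}, because $1-2k-\frac{k+1}2=\frac{1-5k}2$. If $\bs$ has index $m$, the leading coefficient is
\begin{equation}\label{leading}
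b_{\bs,0}=-i^m(2\pi)^{\frac{k-1}2}|\det L_k''(\bs)|^{-1/2}\beta_0^{(k)}(\bs)\neq0.
\end{equation}
This completes the proof of Theorem \ref{poisson}. \qed

\section*{Proof of Theorem \ref{inverse}}

We use the paths which run back and forth along a diameter. Let $D$ be the diameter of $X$, and assume that it is attained by a unique chord, which is nondegenerate. Place its endpoints at $(0,0)$ and $(0,D)$. Near them, $\partial X$ is given by $(x,f_-(x))$ and $(x,D-f_+(x))$, where $f_\pm(0)=f_\pm'(0)=0$. Put
$$d_\pm:=Df_\pm''(0)-1,\qquad\mu:=(d_+d_-)^{-1/2},\qquad c_n^\pm:=\frac{f_\pm^{(n)}(0)}{n!}\big(\pm\sqrt{D/d_\pm}\big)^n.$$
The Hessian of $L_1$ at the diameter is $-D^{-1}\left(\begin{smallmatrix}d_+&1\\1&d_-\end{smallmatrix}\right)$. As this is a nondegenerate maximum, $d_\pm>0$ and $0<\mu<1$.

For each $k$ there are two orthogonal paths with $k$ chords along the diameter. We label them by the starting side $\varsigma=\pm$, so that the $p$-th vertex lies on the side $\varsigma_p=(-1)^p\varsigma$. Let $m_0=m_k=1$, and $m_p=2$ for $0<p<k$. Let $\Gamma=(\Gamma_{pq})_{p,q=0}^k$ be the inverse of the positive definite tridiagonal matrix with diagonal entries $m_p$ and off-diagonal entries $-\mu$. With $\cosh\alpha=1/\mu$, one checks that
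\begin{equation}\label{green}
\Gamma_{pq}=\Gamma_{qp}=\frac{\coth\alpha}{\sinh k\alpha}\cosh(p\alpha)\cosh((k-q)\alpha),\qquad p\leq q.
\end{equation}
For $j\geq1$ we set
$$U_p:=m_p\Gamma_{pp}^{j+1},\qquad V_{pq}:=m_pm_q\big(3\Gamma_{pp}^j\Gamma_{pq}\Gamma_{qq}+2j\Gamma_{pp}^{j-1}\Gamma_{pq}^3\big).$$

\begin{lem}\label{topterms}
For the path $\bs$ with $k$ chords and label $\varsigma$, we have
\begin{equation}\label{b0}
b_{\bs,0}=\mathsf c_k\,D^{\frac{1-5k}2}(\det\Gamma)^{1/2}\prod_{p=0}^kd_{\varsigma_p}^{-1/2},
\end{equation}
where $\mathsf c_k\neq0$ depends only on $k$. For $j\geq1$,
\begin{equation}\label{bj}
\frac{(-1)^j}{(2j+1)!!}\,\frac{b_{\bs,j}}{b_{\bs,0}}=\iota_j\sum_{p,q}V_{pq}\,c_{2j+1}^{\varsigma_p}c_3^{\varsigma_q}-\sum_pU_p\,c_{2j+2}^{\varsigma_p}+\cdots,
\end{equation}
where $\iota_1=1/2$ and $\iota_j=1$ for $j\geq2$. The dots denote a universal function of $D$ and the $2j$-jets of $f_\pm$ at $0$.
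\end{lem}

\begin{proof}
Let $x_p$ be the abscissa of the $p$-th vertex, and put $x_p=\varsigma_p\sqrt{D/d_{\varsigma_p}}\,y_p$. Then
\begin{align*}
L_k&=\sum_{p=1}^k\sqrt{(x_p-x_{p-1})^2+\big(D-f_{\varsigma_p}(x_p)-f_{\varsigma_{p-1}}(x_{p-1})\big)^2}\\
&=kD-\tfrac12\,y\cdot\Gamma^{-1}y+\sum_{n\geq3}\Phi_n(y),
\end{align*}
where $\Phi_n$ is homogeneous of degree $n$. Together with \eqref{leading} this gives \eqref{b0}. The derivative of $L_k$ with respect to the value $f_{\varsigma_p}(x_p)$ is $-m_p+O(|x|^2)$. Hence $\Phi_n=-\sum_pm_pc_n^{\varsigma_p}y_p^n$, up to terms which depend only on $D$ and the $(n-2)$-jets. For $n=3$ there are no such terms.

In the variables $x_p$, the amplitude in \eqref{balianbloch} is $\beta:=\beta^{(k)}\prod_p(1+f'_{\varsigma_p}(x_p)^2)^{1/2}$. Let $\mathbb E$ denote the formal Gaussian expectation with covariance $-\Gamma$. By Lemma \ref{phase},
$$\frac{b_\bs}{b_{\bs,0}}=\mathbb E\Big[\frac{\beta(h^{1/2}y)}{\beta_0(0)}\exp\Big(-\sum_{n\geq3}h^{n/2-1}\Phi_n(y)\Big)\Big].$$
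The coefficient of $h^j$ contains at most $2(j-i)$ derivatives of $\beta_i$. By Lemma \ref{amplitude}, these depend on jets of order $2j+1-i$, which is at most $2j$ if $i\geq1$.

The function $\beta_0$ is built from the $\ell_i$, the sines $\omega_i^\pm$ and the factors $(1+f'^2)^{1/2}$. At normal incidence, each of these is stationary in $x$, and also as a function of the slopes $f'_{\varsigma_p}(x_p)$. So $\rd\beta_0(0)=0$, and the derivatives of $\beta_0$ of order at most $2j$ at $0$ depend only on the $2j$-jets.

Consequently, derivatives of $f_\pm$ of order greater than $2j$ occur only in the terms $\iota_j\mathbb E[\Phi_{2j+1}\Phi_3]-\mathbb E[\Phi_{2j+2}]$. Wick's formula gives
$$m_p\mathbb E[y_p^{2j+2}]=(-1)^{j+1}(2j+1)!!\,U_p,\qquad m_pm_q\mathbb E[y_p^{2j+1}y_q^3]=(-1)^j(2j+1)!!\,V_{pq},$$
and \eqref{bj} follows.
\end{proof}

At each order $j$, four new Taylor coefficients appear in \eqref{bj}. The next lemma allows us to separate them by varying $k$.

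\begin{lem}\label{independence}
There is a closed, discrete subset $\mathcal E$ of $(0,1)$ such that the following holds for $\mu\notin\mathcal E$.
\begin{enumerate}[a)]
\item For every $j\geq1$, the three vectors $\big(\sum U_p,\ \sum V_{pq},\ \sum(-1)^{p+q}V_{pq}\big)$ for $k=1,3,5$ are linearly independent.
\item For $j=1$, the two vectors $\big(\sum(-1)^pU_p,\ \sum(-1)^pV_{pq}\big)$ for $k=2,4$ are linearly independent.
\item For every $j\geq1$ and $k=2$, we have $\sum(-1)^pU_p\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{green}, $\Gamma_{pp}<\Gamma_{00}=\Gamma_{kk}$ for $0<p<k$. This gives c) for all $\mu$, since the sum equals $2\Gamma_{00}^{j+1}-2\Gamma_{11}^{j+1}$.

The determinants in a) and b) are rational functions of $\mu$. We first show that none of them vanishes identically. As $\mu\to0$,
$$m_p\Gamma_{pp}=1+\mu^2\sum_{|q-p|=1}\frac1{m_pm_q}+O(\mu^4),\qquad \Gamma_{pq}\sim\frac{2(\mu/2)^{|p-q|}}{m_pm_q}\quad(p\neq q).$$
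For a), put $x=2^{-j}$ and $n=2j+3$, and replace the three entries by the combinations
$$\sum U_p,\qquad\frac1{3\mu}\sum_{p+q\text{ odd}}V_{pq},\qquad\frac1{\mu^2}\Big(\sum_{p+q\text{ even}}V_{pq}-n\sum U_p\Big).$$
Their limits at $\mu=0$ are $(2,2,2n)$ for $k=1$, and
$$\Big(2+(k-1)x,\quad1+kx,\quad n\big(1+\tfrac{kx}2\big)+\tfrac32\big(1+(k-1)x\big)\Big)$$
for $k=3,5$. The determinant of these three rows is $4jx(1-x)\neq0$.

In b) the matrix $V$ is symmetric, so the terms with $p+q$ odd cancel. As $\mu\to0$, the pair
$$\Big(\sum(-1)^pU_p,\quad\mu^{-2}\Big(\sum(-1)^pV_{pq}-5\sum(-1)^pU_p\Big)\Big)$$
tends to $(3/2,11/2)$ for $k=2$ and to $(3/2,19/4)$ for $k=4$. These are independent. Thus each determinant has finitely many zeros, and we let $\mathcal E$ be the set of all these zeros in $(0,1)$.

It remains to show that, on a compact subset of $(0,1)$, the determinant in a) has no zeros for large $j$. Divide the row for $k$ by $2\Gamma_{00}^{j-1}\coth^2\alpha/\sinh^2k\alpha$. The terms with $0<p<k$ are then exponentially small in $j$, and the terms with $p=0$ and $p=k$ contribute equally. Summing the geometric series in $q$, we find that the row equals
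$$\big(\xi^2,\ \tfrac14\coth\alpha\;T_+(\xi),\ \tfrac14\coth\alpha\;T_-(\xi)\big),\qquad\xi=\cosh k\alpha,$$
up to exponentially small terms. Here $t_m^+=\coth(m\alpha/2)$, $t_m^-=\tanh(m\alpha/2)$ and
$$T_\pm(\xi)=3(t_1^\pm+t_3^\pm)(2\xi^2\pm\xi)+2j\big(4t_3^\pm\xi^2+3t_1^\pm-t_3^\pm\big).$$
The determinant of the coefficients of the three quadratics $\xi^2,T_+,T_-$ is, up to sign,
$$6j\big((t_1^++t_3^+)(3t_1^--t_3^-)+(t_1^-+t_3^-)(3t_1^+-t_3^+)\big).$$
This is positive, because $3t_1^\pm>t_3^\pm>0$. The three values of $\xi$ are distinct. Hence the normalized determinant has modulus at least $cj$ for large $j$, locally uniformly in $\mu$.
\end{proof}

\begin{deef}\label{defG}
Let $\mathcal G$ be the set of all $X\in\mathcal D$, not necessarily analytic, such that:
\begin{enumerate}[(G1)]
\item all orthogonal paths of length at most $5D$ are nondegenerate;
\item exactly one chord has length $D$, and every orthogonal path of length $D$, $2D$, $3D$, $4D$ or $5D$ runs back and forth along it;
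\item $d_+\neq d_-$, $|c_3^+|\neq|c_3^-|$ and $\mu\notin\mathcal E$.
\end{enumerate}
\end{deef}

\begin{lem}
The set $\mathcal G$ is open and dense in $\mathcal D$.
\end{lem}

\begin{proof}
By \eqref{halpern}, orthogonal paths of bounded length have a bounded number of chords and stay in compact subsets of the $\Delta_k$, locally uniformly in $X$. Openness follows from the implicit function theorem and the fact that $\mathcal E$ is closed.

For density we use two theorems of Petkov and Stojanov \cite{ps1,ps2}. For a residual set of smooth boundaries, distinct primitive periodic billiard orbits have rationally independent lengths, and no linearized Poincar\'e map of a periodic orbit has a root of unity as an eigenvalue. An orthogonal path followed by its reverse is a periodic orbit of twice the length. Thus the first property implies (G2). A null vector of $L_k''$ extends by even reflection to a null vector of the Hessian of the length of this periodic orbit, and then the Poincar\'e map has the eigenvalue $1$. Thus the second property implies (G1).

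Conditions (G1) and (G2) together are open. We can therefore achieve (G3) by adding small multiples of $x^2$ and $x^3$ to $f_\pm$ near $0$.
\end{proof}

Now let $X,\tilde X\in\mathcal G$ have real analytic boundaries and diameters $D\leq\tilde D$, and suppose that $\M_X=\M_{\tilde X}$. By (G1) and compactness, Theorem \ref{poisson} applies to both domains with some $T>5D$. The holomorphic extensions of the two magnitude functions agree.

For each $l<T$, the total formal series which multiplies $\e^{-Rl}$ in \eqref{poissonformula} is the same for $X$ and $\tilde X$. Otherwise, take the least $l$ for which the series differ. The terms of smaller length cancel up to negligible truncation errors. On a ray sufficiently close to the imaginary axis, we would then have $\M_X-\M_{\tilde X}\sim cR^a\e^{-Rl}$ for some $a$ and some $c\neq0$, a contradiction.

By \eqref{local}, the two perimeters agree. The perimeter of a convex domain lies between $2$ and $\pi$ times its diameter, so $\tilde D\leq\pi D/2<T$. For $l>0$, the power $R^{-2}$ occurs in \eqref{poissonformula} only for paths with one chord. By \eqref{b0}, the diameter is the largest $l$ for which $R^{-2}\e^{-Rl}$ has a non-zero coefficient. Hence $D=\tilde D$. By (G2), for each $k\leq5$ the sum of the two series $b_\bs$ of the $k$-fold diameter is the same for both domains. We show that these five sums determine the Taylor series of $f_\pm$.

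By \eqref{b0}, the leading coefficient for $k=1$ determines $\mu/\sqrt{1-\mu^2}$, and hence $\mu$. The leading coefficient for $k=2$ then determines $d_+^{-1/2}+d_-^{-1/2}$. Position both domains so that $d_+>d_-$. Then they have the same $d_\pm$, and thus the same $2$-jets of $f_\pm$.

Write $c_n^\pm=u_n\pm v_n$, so that $c_n^{\varsigma_p}=u_n+\varsigma(-1)^pv_n$. Condition (G3) gives $u_3v_3\neq0$. Suppose that the $2j$-jets are known for some $j\geq1$. The explicit terms in \eqref{bj} equal $W_k+\varsigma W_k'$, where
\begin{align*}
W_k&=\iota_j\Big(u_{2j+1}u_3\sum V_{pq}+v_{2j+1}v_3\sum(-1)^{p+q}V_{pq}\Big)-u_{2j+2}\sum U_p,\\
W_k'&=\iota_j\Big(v_{2j+1}u_3\sum(-1)^pV_{pq}+u_{2j+1}v_3\sum(-1)^qV_{pq}\Big)-v_{2j+2}\sum(-1)^pU_p.
\end{align*}
For odd $k$ the two paths have the same $b_{\bs,0}$, so $W_1$, $W_3$ and $W_5$ are known. By Lemma \ref{independence} a), they determine
$$u_{2j+2},\qquad u_{2j+1}u_3,\qquad v_{2j+1}v_3,$$
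and hence also $W_2$ and $W_4$. For even $k$, the two coefficients $b_{\bs,0}$ are proportional to $d_\varsigma^{-1/2}$ and are therefore different. So $W_2'$ and $W_4'$ are known as well.

Let $j=1$. We have found $u_4$, $u_3^2$ and $v_3^2$. Since $V$ is symmetric, Lemma \ref{independence} b) shows that $W_2'$ and $W_4'$ determine $v_4$ and $u_3v_3$. So $(u_3,v_3)$ is determined up to a common sign. The reflection $x\mapsto-x$ changes this sign. After applying it to $\tilde X$ if necessary, the two domains have the same $4$-jets.

Let $j\geq2$. Since $u_3v_3\neq0$, we have found $u_{2j+1}$, $v_{2j+1}$ and $u_{2j+2}$. By Lemma \ref{independence} c), $W_2'$ then determines $v_{2j+2}$.

By induction, the functions $f_\pm$ of the two domains have the same Taylor series. The closed analytic curves $\partial X$ and $\partial\tilde X$ therefore share an arc, and so they coincide. This completes the proof of Theorem \ref{inverse}. \qed

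\end{document}
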